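\documentclass[12pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\mC}{\mathcal{C}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{Open books and the strong Heegaard gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K32; Secondary 57K20, 57M10}
\keywords{Heegaard splitting, open book decomposition, finite cover}

\begin{abstract}
We show that every closed, orientable hyperbolic 3-manifold has covers of arbitrarily large degree $n$ with strongly irreducible Heegaard splittings of genus $O(\sqrt{n})$. Thus Lackenby's strong Heegaard gradient conjecture fails for every manifold to which it applies. The splittings are induced by open books whose monodromies can be given arbitrarily large displacement in the arc and curve complex.
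\end{abstract}

\maketitle

A \textit{Heegaard splitting} of a closed, connected, orientable 3-manifold $M$ is a decomposition of $M$ into two handlebodies with a common boundary. It is \textit{strongly irreducible} if each essential disk in one handlebody meets each essential disk in the other. Lifting a splitting to a cover of degree $n$ multiplies its Euler characteristic by $n$, but the cover may have far smaller splittings. For instance, the cyclic covers of a hyperbolic surface bundle dual to the fiber have bounded Heegaard genus. Bachman and Schleimer~\cite{bs} showed that the genus of a strongly irreducible splitting of these covers must nevertheless grow linearly with $n$.

Lackenby~\cite{lack:tau} proposed that this is a general phenomenon. Let $\chi^{sh}_-(M)$ be the least value of $2g-2$ over the genera $g$ of strongly irreducible splittings of $M$, or infinity if there are none. The \textit{strong Heegaard gradient} of $M$ is the lower limit of $\chi^{sh}_-(M')/n$ over the finite covers $M'$ of $M$, where $n$ is the degree. His \textit{strong Heegaard gradient conjecture} states that this number is positive for every closed, orientable hyperbolic 3-manifold. He showed that this conjecture and the Lubotzky--Sarnak conjecture together imply the virtual Haken conjecture, and he established linear growth for cyclic covers dual to a surface and for congruence covers of arithmetic manifolds. In~\cite{lack:asymp} he proved that $\chi^{sh}_-$ grows at least as fast as $\sqrt{n}$ along regular covers.

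The companion conjecture, that a hyperbolic 3-manifold whose covers have sublinear Heegaard genus is virtually fibered, follows from Agol's theorem~\cite{agol:vh}. To our knowledge the strong conjecture has remained open. We will show that it is always false.

\begin{Thm}
\label{mainthm}
For every closed, orientable hyperbolic 3-manifold $M$ there is a constant $C$ such that, for infinitely many $n$, some connected cover of $M$ of degree $n$ has a strongly irreducible Heegaard splitting of genus at most $C\sqrt{n}$. In particular, the strong Heegaard gradient of $M$ is zero.
\end{Thm}

The exponent is the one in Lackenby's lower bound. However, we do not arrange for our covers to be regular, and we do not know whether linear growth can fail along regular covers. It does fail along towers that converge to hyperbolic space:

\begin{Coro}
\label{towercoro}
Every closed, orientable hyperbolic 3-manifold has a tower of finite covers, with degrees $n_i$ and injectivity radii tending to infinity, that have strongly irreducible splittings of genera $g_i$ with $g_i/n_i \to 0$.
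\end{Coro}

The splittings come from open books. Recall that an \textit{open book decomposition} consists of a link, the \textit{binding}, and a fibration of its complement over the circle whose fibers are the interiors of Seifert surfaces, the \textit{pages}. If $P$ is a page then two pages together form a Heegaard surface of genus $1 - \chi(P)$. Let $\mC(P)$ be the graph whose vertices are the isotopy classes of essential arcs and essential, non-peripheral simple loops in $P$, with edges between classes that have disjoint representatives. The \textit{displacement} of the monodromy $\phi$ is the minimum of $d(v, \phi(v))$ over the vertices $v$.

Johnson~\cite{johnson}, using a version of $\mC(P)$ that also records twisting along $\partial P$, proved that if the displacement exceeds a linear function of $-\chi(P)$ then the induced splitting is the only one of minimal genus. Strong irreducibility requires much less: displacement five is enough, whatever the page. Theorem~\ref{mainthm} is therefore a consequence of the following:

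\begin{Thm}
\label{bookthm}
For every closed, orientable hyperbolic 3-manifold $M$ and every $d$ there is a constant $C$ such that, for infinitely many $n$, some connected cover of $M$ of degree $n$ has an open book decomposition with displacement at least $d$ whose page $P$ satisfies $-\chi(P) \leq C\sqrt{n}$.
\end{Thm}

Here is the idea. We find a fibered cover $M_1$ of $M$ whose monodromy has a singularity with a large number $r$ of prongs. We then construct a 2-complex $X$ in which $r$ surfaces transverse to the suspension flow meet along two closed orbits, and embed a single copy of $X$ in a cover $M_2 \to M_1$ of large degree $k$. In the complement of the two orbits, the sum of the fiber and $s$ copies of $X$ is a fiber $P$ with $-\chi(P) = O(k+s)$. Its boundary wraps $rs$ times around each orbit, so $P$ is the page of an open book in an unbranched cyclic cover of $M_2$ of degree $rs$. When $s$ is comparable to $k$, the page has size about $k$ and the total degree is about $k^2$. The main work is to choose $M_2$ so that the flow can get from anywhere to anywhere else while crossing $X$ only a few times. This forces the displacement to be at least $r/8$.

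Section~\ref{disksect} relates displacement to strong irreducibility. In Sections~\ref{fansect} and~\ref{prongsect} we find $M_1$, using a theorem of Sun~\cite{sun} and Agol's fibering criterion~\cite{agol:rfrs}. The complex $X$ is built in Section~\ref{transsect} from the cut and cross-join surfaces of Cooper, Long and Reid~\cite{clr}. We choose $M_2$ in Sections~\ref{boxsect} and~\ref{coversect}, estimate the displacement in Section~\ref{distsect} and prove the theorems in Section~\ref{proofsect}.

\section{Disks and displacement}
\label{disksect}

Johnson notes in~\cite{johnson} that high displacement implies strong irreducibility. We need a threshold that is independent of the page. The first Lemma is a version of an estimate of Masur and Schleimer~\cite{ms} for disks in interval bundles.

\begin{Lem}
\label{disklem}
Let $D \subset P \times [0,1]$ be a properly embedded disk whose boundary meets $\partial P \times [0,1]$ in a non-empty collection of vertical arcs and meets $P \times \{0,1\}$ in essential arcs. Then some arc of $\partial D$ in $P \times \{0\}$ and some arc of $\partial D$ in $P \times \{1\}$ project to vertices of $\mC(P)$ at distance at most one.
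\end{Lem}

\begin{proof}
We may assume that the height function on $D$ is Morse, with distinct critical values and no critical points near $\partial D$. A regular level set consists of loops and of disjoint arcs that pair up the vertical arcs of $\partial D$. An outermost level arc joins two vertical arcs that are consecutive in $\partial D$, so it is properly homotopic to the horizontal arc of $\partial D$ between them.

Call a regular level \textit{low} if it contains an arc properly homotopic to an arc of $\partial D \cap (P \times \{0\})$, and define \textit{high} similarly using $P \times \{1\}$. Every regular level is low or high, those near $0$ are low and those near $1$ are high. Thus there are a low level and a high level with at most one critical value between them. Since $D$ is two-sided, the level sets on either side of a critical value have projections to $P$ that are disjoint up to isotopy.
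\end{proof}

\begin{Lem}
\label{stronglem}
An open book with displacement at least five induces a strongly irreducible Heegaard splitting.
\end{Lem}

\begin{proof}
Write the handlebodies as $P \times [0,1]$ and $P \times [1,2]$, where $P \times \{2\}$ is glued to $P \times \{0\}$ by $\phi$. Suppose they contain essential disks with disjoint boundaries. Isotope the union of the two boundaries to meet the binding minimally. Each boundary meets the binding, because the pages are $\pi_1$-injective in the handlebodies, and meets the pages in essential arcs.

Lemma~\ref{disklem} gives arcs $a_0$, $a_1$ of the first disk, at levels $0$ and $1$, and arcs $b_1$, $b_2$ of the second, at levels $1$ and $2$, with $d(a_0,a_1) \leq 1$ and $d(b_1,b_2) \leq 1$. The boundaries are disjoint, so $d(a_1,b_1) \leq 1$ and $d(a_0, \phi(b_2)) \leq 1$. Hence $d(b_2, \phi(b_2)) \leq 4$.
\end{proof}

\section{Fans}
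\label{fansect}

We will use two facts about a finitely generated subgroup $H$ of the fundamental group of a closed hyperbolic 3-manifold $M$. We write $M_H$ for the corresponding cover.

\begin{itemize}
\item[(A)] Either $H$ has finite index, or $H$ is a closed surface group, or $H$ is convex cocompact with non-empty domain of discontinuity. This follows from the tameness and covering theorems~\cite{agol:tame, cg, canary}.
\item[(B)] The subgroup $H$ is an intersection of finite index subgroups. Equivalently, each compact subset of $M_H$ embeds in an intermediate finite cover of $M$. If $H$ is convex cocompact then it is a retract of a finite index subgroup. See~\cite{agol:vh, hw}.
\end{itemize}
The first two sentences of (B) also hold for surfaces, by Scott's theorem~\cite{scott}.

\begin{Def}
An \textit{$r$-fan} is a 2-complex made of two circles, called \textit{hubs}, and $r$ compact, connected, orientable surfaces of negative Euler characteristic, called \textit{blades}. Each blade has two boundary components, one attached homeomorphically to each hub. We require that the blades can be oriented so that they all have the same oriented boundary.
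\end{Def}

An $r$-fan is aspherical, its second Betti number is $r-1$, and each hub is non-zero in its rational homology. If $r \geq 3$ and the fundamental group of an $r$-fan embeds in $\pi_1(M)$, it therefore falls under the third case of (A).

\begin{Lem}
\label{facinglem}
For every $r \geq 3$, a closed, orientable hyperbolic 3-manifold $M$ has a finite cover $M'$ containing a closed, transversely oriented surface $S$ with the following properties:
\begin{enumerate}
\item $S$ minimizes the Thurston norm in its homology class and has no sphere or torus components.
\item There is an element $\gamma \in \pi_1(M')$, non-zero in rational homology, that preserves each of $r$ distinct components $\tS_1, \dots, \tS_r$ of the preimage of $S$ in the universal cover. Each $\tS_i$ lies on the positive side of all the others.
\end{enumerate}
\end{Lem}

\begin{proof}
Building on the work of Kahn and Markovic~\cite{km}, Sun~\cite{sun} proved that for every $q \geq 2$ there is a $\pi_1$-injective map to $M$ from a complex of the following form: a compact, connected, orientable surface $A$ with $\chi(A) < 0$ and two boundary components, each of which is wrapped $q$ times around its own circle. Take $q = 2r$. Map the fundamental group of this complex to $\ZZ/q$ by sending the two circles to generators and $\pi_1(A)$ to zero. The corresponding cover is a $2r$-fan $Y$ whose blades are copies of $A$. Let $H = \pi_1(Y) \subset \pi_1(M)$.

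A compact core of $M_H$ is homotopy equivalent to a thickening of $Y$, which is a book of interval bundles. By Johannson's theorem~\cite{johannson}, such a homotopy equivalence can only change the cyclic order of the blades around the hubs (compare~\cite{ac}). So the core is a regular neighborhood of an embedded copy of $Y$. By (B), it embeds in a finite cover $M'$ whose fundamental group retracts onto $H$. Let $\gamma$ be the first hub. Because of the retraction, $\gamma$ is non-zero in $H_1(M';\mathbb{Q})$.

Number the blades $A_1, \dots, A_{2r}$ in cyclic order around $\gamma$. Orient them transversely so that $A_{2j-1}$ and $A_{2j}$ both point out of the wedge between them. Near $\gamma$, round off each of these $r$ wedges and pull it away from $\gamma$. This joins $A_{2j-1}$ to $A_{2j}$ by an annulus whose positive side faces $\gamma$. At the second hub, $r$ blades point in each direction of rotation, so we can join them in oppositely directed pairs by disjoint annuli. The result is a closed, transversely oriented surface $S$ with $\chi(S) = 2r\chi(A)$.

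The $r$ annuli near $\gamma$ lift to $\gamma$-invariant strips that face a common lift of the hub. This lift separates its adjacent blades from one another in the universal cover of $Y$,so the strips lie in distinct components of the preimage of $S$. This gives (2).

For (1), let $S'$ be a surface without sphere components that is homologous to $S$. The retraction gives a map $S' \to Y$ with degree $\pm 1$ over each blade. Make it transverse to loops parallel to the boundaries of the blades, and remove trivial loops from their preimage by a homotopy. The part of $S'$ over each blade has Euler characteristic at most $\chi(A)$ by Kneser's inequality, and the remaining parts have non-positive Euler characteristic. So $\chi(S') \leq \chi(S)$.
\end{proof}

\section{Singularities with many prongs}
\label{prongsect}

Let $F$ be the fiber of a closed hyperbolic surface bundle. The fundamental group of the bundle acts on the circle at infinity of the universal cover of $F$. An element $\gamma \notin \pi_1(F)$ acts as a lift of a non-zero power of the pseudo-Anosov monodromy. We recall its dynamics from Nielsen--Thurston theory~\cite{cb}. If this lift fixes a point with $p \geq 2$ prongs, then it has exactly $2p$ periodic points on the circle. They are the ends of the stable and unstable prongs, and are alternately attracting and repelling. Otherwise it has exactly two periodic points.

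\begin{Lem}
\label{pronglem}
For every $r \geq 3$, a closed, orientable hyperbolic 3-manifold has a finite cover that fibers over the circle so that the pseudo-Anosov monodromy has a singularity with at least $r$ prongs.
\end{Lem}

\begin{proof}
Take $M'$, $S$ and $\gamma$ from Lemma~\ref{facinglem}. Agol~\cite{agol:rfrs, agol:vh} proved that every second homology class of a closed hyperbolic 3-manifold pulls back, in some finite cover, to the closure of a fibered cone. Norm minimizing surfaces remain so in finite covers~\cite{gabai}. After passing to a cover and replacing $\gamma$ by a power, we may therefore assume that $[S]$ lies in the closure of a fibered cone. Choose a fibration in the open cone whose class is non-zero on $\gamma$, and let $F$ be its fiber.

Since $S$ is incompressible, it can be isotoped so that each component is a fiber or has only saddle tangencies with the fibers. The norm of $[S]$ is computed by the Euler class of the fibration, so the transverse orientations agree at every tangency~\cite{thurston}. A partition of unity then gives a flow that is positively transverse to both $S$ and the fibers.

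In the universal cover, identify the space of flow lines with a plane $\widetilde{F}$ over a fiber transverse to $S$. A flow line crosses each plane $\tS_j$ at most once, so $\tS_j$ projects homeomorphically to a $\gamma$-invariant open set $\Omega_j \subset \widetilde{F}$. A flow line that crossed $\tS_i$ and later $\tS_j$ would show that $\tS_i$ lies on the negative side of $\tS_j$. Thus the sets $\Omega_j$ are pairwise disjoint.

Choose a $\gamma$-invariant line in $\tS_j$. Its two ends lie on opposite sides of $\widetilde{F}$, so some component $\ell_j$ of $\tS_j \cap \widetilde{F}$ separates them in $\tS_j$. This component is a line covering an essential loop of $F$. Its translates under $\gamma$ are disjoint and all separate the same two ends, so $\ell_j$ lies between $\gamma^{-1}\ell_j$ and $\gamma\ell_j$. The two halves of $\tS_j \setminus \ell_j$ project to opposite sides of $\ell_j$ in $\widetilde{F}$. Hence, after projection, $\ell_j$ separates $\gamma^{-1}\ell_j$ from $\gamma\ell_j$ in $\widetilde{F}$. The same holds for every positive power of $\gamma$.

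Pass to a power of $\gamma$ that fixes all its $2p$ periodic points on the circle. It acts as a translation on each of the $2p$ complementary intervals. The endpoints of $\ell_j$ lie in these intervals, since a pseudo-Anosov map has no periodic loops. We claim that the $2r$ endpoints of $\ell_1, \dots, \ell_r$ lie in $2r$ different intervals.

Suppose both endpoints of $\ell_j$ lie in one interval, and let $J$ be the subinterval between them. The translates of $J$ cannot be nested and their endpoints are unlinked, so their interiors are disjoint. Then $\gamma^{-1}\ell_j$ and $\gamma\ell_j$ lie on the same side of $\ell_j$, a contradiction. Next, suppose one interval contains an endpoint of $\ell_i$ and an endpoint of $\ell_j$ with $i \neq j$. Then the translates of $\ell_i$ have endpoints on both sides of $\ell_j$. This is impossible because they lie in the connected set $\Omega_i$, which misses $\ell_j$. The claim follows, so $p \geq r$.
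\end{proof}

\section{Transverse fans}
\label{transsect}

Until the final section, $M_1$ will be the mapping torus of a pseudo-Anosov map of a closed, oriented surface $F$ that has a singularity with exactly $r \geq 3$ prongs. Let $\lambda$ be the dilatation, let $\Gamma = \pi_1(M_1)$ and let $\tau : \Gamma \to \ZZ$ be the class of the fibration.

Let $\mO$ be the universal cover of $F$, with its singular flat metric. We call the invariant foliations horizontal and vertical. They are minimal in $F$ and in all its finite covers, and no leaf joins two singular points. In $\mO$, a horizontal leaf and a vertical leaf, singular or not, meet at most once. The horizontal and vertical prongs at a singular point cut $\mO$ into open sets that we call the \textit{quadrants} at that point.

Write the universal cover of $M_1$ as $\tM = \mO \times \RR$. The suspension flow $\psi_t$ is translation in the second factor, and $g \in \Gamma$ acts by $(z,t) \mapsto (gz, t + \tau(g))$. We give the level $\mO \times \{t\}$ the metric $\lambda^{2t}dx^2 + \lambda^{-2t}dy^2$, so that $\Gamma$ takes levels isometrically to levels. On $\mO$, the element $g$ multiplies vertical lengths by $\lambda^{\tau(g)}$ and divides horizontal lengths by the same factor. The \textit{shadow} of a subset of $\tM$ is its projection to $\mO$.

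Let $p \in \mO$ be a singular point with $r$ vertical prongs $v_1, \dots, v_r$. Let $Q_j^+$ and $Q_j^-$ be the quadrants on the counterclockwise and clockwise sides of $v_j$, and let $W_j$ be the open set $Q_j^+ \cup v_j \cup Q_j^-$. Choose $\gamma \in \Gamma$ with $\tau(\gamma) > 0$ that fixes $p$ and each of its prongs. The next Lemma is an instance of the construction in~\cite{clr}.

\begin{Lem}
\label{crossjoinlem}
After replacing $\gamma$ by a power, there are subgroups $G_j \subset \Gamma$ containing $\gamma$ and $G_j$-invariant open disks $\Omega_j$, with $v_j \subset \Omega_j \subset W_j$, such that $\Omega_j$ is the universal cover of a closed surface $S_j$ with deck group $G_j$. Moreover, $v_j / \langle \gamma \rangle$ is a simple loop in $S_j$.
\end{Lem}

\begin{proof}
Fix $j$. Choose $c \in \pi_1(F)$ with a flat geodesic axis $C$ that has one endpoint in the interior of the ideal boundary of $Q_j^+$ and the other in that of $Q_j^-$. The frontier of $W_j$ is a geodesic with angle $\pi$ on the side of $W_j$, so $C$ lies in $W_j$ and crosses $v_j$ once. Call the side of $C$ that contains $p$ the near side. The far side is contained in $W_j$.

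The lines $\gamma^n C$ converge to the end of $v_j$. After replacing $\gamma$ by a power, which can be the same for all $j$, the line $C' = \gamma C$ lies on the far side of $C$. Let $\sigma$ be the segment of $v_j$ from $C$ to $C'$, and let $c' = \gamma c \gamma^{-1}$. For large $e$, the usual ping-pong argument shows that the graph $(C / \langle c^e \rangle) \cup \sigma \cup (C' / \langle c'^e \rangle)$ embeds in $\mO / \langle c^e, c'^e \rangle$. By Scott's theorem it embeds in a finite cover $F'$ of $F$.

Cut $F'$ along the two loops of this graph. Use $\gamma$ to glue the far side of the first loop to the near side of the second, and the near side of the first to the far side of the second. The segment $\sigma$ closes up to a simple loop. Let $S_j$ be the component that contains it. This closed surface has charts in $\mO$ with transition maps in $\Gamma$, and hence a developing map from its universal cover to $\mO$.

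The lifts of the two loops cut the universal cover of $S_j$ into a tree of pieces. Each piece develops homeomorphically onto a region bounded by disjoint, properly embedded lines, and adjacent pieces develop to opposite sides of their common line. By induction along the tree, everything beyond such a line develops into the half plane that it cuts off. So the developing map is injective. Let $\Omega_j$ be its image and $G_j$ the holonomy group. The loop $\sigma$ has holonomy $\gamma$ and develops to $v_j$. Finally, the lines $\gamma^n C$ correspond to the edges of a bi-infinite geodesic in the tree. Every piece thus lies on the far side of $\gamma^{-n} C$ for large $n$, and $\Omega_j \subset W_j$.
\end{proof}

In a quadrant at a singular point we use the flat coordinates $x, y > 0$ centered at that point. They are defined on the region $xy < \epsilon$ when $\epsilon$ is small. The \textit{diagonal} of the quadrant is the graph of $t = \frac{1}{2}\log_\lambda (y/x)$ over this region. It meets each level in a segment of slope one, and its closure contains the singular flow line.

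\begin{Lem}
\label{fanlem}
There are a subgroup $H \subset \Gamma$ and an embedded $r$-fan $X \subset M_H$ whose inclusion is a homotopy equivalence, such that the preimage $\tX \subset \tM$ has the following properties:
\begin{enumerate}
\item The open blades of $\tX$ are graphs of continuous, nowhere locally constant functions over pairwise disjoint open subsets of $\mO$.
\item Each lifted hub is a singular flow line with $r$ prongs, whose shadow lies in the shadow of no open blade. The adjacent blades agree near it with the diagonals of every second quadrant. The other $r$ quadrants are disjoint from the shadow of $\tX$.
\end{enumerate}
\end{Lem}

\begin{proof}
The loop $v_j / \langle \gamma \rangle$ does not separate $S_j$, since $\tau(\gamma) \neq 0$. Let $A_j$ be the result of cutting along it. The surface $S_j$ is orientable and is not a torus, so $\chi(A_j) < 0$. It has one boundary component $\partial^+ A_j$ on the side of $Q_j^+$ and one, $\partial^- A_j$, on the side of $Q_j^-$.

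Choose a continuous, nowhere locally constant function $t$ on $\Omega_j \setminus G_j v_j$ with $t(gz) = t(z) + \tau(g)$ for $g \in G_j$, whose graph agrees near $v_j$ with the diagonals of $Q_j^+$ and $Q_j^-$. This amounts to extending a circle-valued function from two collars of $A_j$ in a given homotopy class. The graph defines a map from the interior of $A_j$ to $M_1$, and each end of this surface is compactified by a copy of the circle $(\{p\} \times \RR) / \langle \gamma \rangle$. Identify all the circles $\partial^+ A_j$ with one copy of this circle and all the $\partial^- A_j$ with a second copy. We obtain an $r$-fan $X$ and a map $X \to M_1$.

Lift this map to the universal cover of $X$, which is a tree of blades and hubs. Each open blade maps to a graph over a translate of a component of $\Omega_j \setminus G_j v_j$. A component adjacent to $v_j$ lies in $Q_j^+$ or $Q_j^-$ because $\Omega_j \subset W_j$. So the $r$ blades at a hub have shadows in $r$ pairwise non-adjacent quadrants.

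Consider a blade with shadow $U$ and two distinct hubs in its boundary, with shadows $q$ and $q'$. These points are distinct. Indeed, an element of $G_j$ that fixes $p$ must preserve $W_j$ and hence $v_j$, so distinct translates of $v_j$ in $\Omega_j$ start at distinct points. Let $Q$ and $Q'$ be the quadrants at $q$ and $q'$ that contain $U$. No leaf joins two singular points, so $q' \in Q$ and $q \in Q'$. The frontier of $Q$ consists of a horizontal ray and a vertical ray from $q$. Each meets the prongs at $q'$ at most once, so it enters no quadrant at $q'$ other than $Q'$ and its two neighbors. It follows that every other quadrant at $q'$ is contained in $Q$.

Now let $U_0, q_1, U_1, q_2, \dots, q_n, U_n$ be the shadows of the blades and hubs along an embedded path in the tree, and let $Q_i$ be the quadrant at $q_i$ that contains $U_i$. We have just shown that $Q_{i+1} \subset Q_i$ and $q_{i+1} \in Q_i$. So everything beyond $q_1$ has its shadow in $Q_1$, which is disjoint from $U_0$ and $q_1$. Thus distinct open blades and hubs have disjoint shadows, and the unused quadrants at a hub miss all of them. In particular the lifted map is injective. Hence $\pi_1(X)$ is isomorphic to its image $H$, and $X$ embeds in $M_H$.
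\end{proof}

Orient the blades transversely by the flow. At a given hub, the flow crosses all $r$ blades in the same direction of rotation. Therefore a meridian of either hub has intersection number $\pm r$ with $X$. On the other hand, by Lemma~\ref{fanlem}, a flow line in $\tM$ other than a hub meets $\tX$ at most once. The contrast between these two numbers will be the source of the displacement.

\section{Boxes and connections}
\label{boxsect}

Fix a small $\eta > 0$. A \textit{box} in $\tM$ is a square of side $\eta$ in an integer level, with horizontal and vertical sides and with one corner at a singular point. We take $\eta$ small enough that a box contains no other singular point. There is one box for each singular point, quadrant and integer level, and there are finitely many $\Gamma$-orbits of boxes. A box in a cover of $M_1$ is the image of a box in $\tM$. Choose $\Gamma$-equivariantly a base point in the interior of each box, lying in no translate of $\tX$.

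By reducing $\eta$, we can arrange that
\begin{equation}
\label{boxeq}
|\alpha \cdot \tX| \leq 1 \quad \text{for every path $\alpha$ in the interior of a box,}
\end{equation}
where the dot is the algebraic intersection number and the endpoints of $\alpha$ are not in $\tX$. To see this, note that a small enough box either has interior disjoint from $\tX$ or has the shadow of its interior in the shadow of a single blade, over which $\tX$ is a graph. Since $X$ is compact, only finitely many $H$-orbits of corners need to be considered.

\begin{Def}
A \textit{connection} in $\tM$ is a pair of boxes $b$, $b'$, with $b'$ at a higher level than $b$, whose shadows cross in the following way: their intersection is a rectangle that runs the full height of the shadow of $b$, missing its vertical sides, and the full width of the shadow of $b'$, missing its horizontal sides. The \textit{length} of the connection is the difference between the levels.
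\end{Def}

A \textit{track} of the connection is a flow segment from the interior of $b$ to the interior of $b'$. Joining its ends to the base points, within the interiors of the boxes, gives the \textit{path} of the connection. This path is well defined up to homotopy in the complement of the singular flow lines. If $(b,b')$ and $(b',b'')$ are connections then so is $(b,b'')$. Its tracks pass through $b'$, so its path is the concatenation of the two paths. A connection in a cover of $M_1$ is the image of one in $\tM$.

From now on, distances are measured in the hyperbolic metric on $M_1$. Fix a Markov partition for the monodromy. We will use a constant $\Delta$ larger than the diameters of the boxes, of the rectangles in this partition and of the flow segments of unit time.

\begin{Lem}
\label{mixinglem}
There is an integer $m$ such that, if $\Delta$ is large enough, the following holds. Let $z$, $z'$ be interior points of boxes $b$, $b'$ in $\tM$, let $T, T' \geq 0$ be integers and let $n$ be $T + T' + m$ or $T + T' + m + 1$. Then for some $g \in \Gamma$ there is a connection of length $n$ from $b$ to $gb'$. It has a track whose point at time $t$ is within $\Delta$ of $\psi_t(z)$ for $t \leq T + m$, and whose point at time $n - t$ is within $\Delta$ of $g\psi_{-t}(z')$ for $t \leq T' + m$.
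\end{Lem}

\begin{proof}
In $\psi_T(b)$, choose a subrectangle $B$ of width $\eta$ and full height that contains $\psi_T(z)$. In $\psi_{-T'}(b')$, choose a subrectangle $B'$ of height $\eta$ and full width that contains $\psi_{-T'}(z')$. Flowing $B$ for time $n - T - T'$ gives a strip of width at least $\lambda^m \eta$ and height at most $\lambda^{-m}\eta$.

The horizontal foliation of $F$ is minimal, so every sufficiently long horizontal segment meets every vertical segment of length $\eta/3$. If $m$ is large, the middle third of the horizontal core of the strip therefore meets the middle third of the vertical core of a translate $gB'$. The strip is then long and thin enough to cross $gB'$ completely, so $(b, gb')$ is a connection. It has a track through $B$ and $gB'$. For $0 \leq t \leq T$ the rectangle $\psi_{t-T}(B)$ has both sides at most $\eta$ and contains $\psi_t(z)$, and the next $m$ units of time add a bounded distance. The other end is symmetric.
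\end{proof}

The function $t$ on $\tM = \mathbb{H}^3$ is coarsely Lipschitz, so the flow lines are uniform quasi-geodesics. Each has a forward and a backward endpoint, which vary continuously with its shadow. Call a point of $\mO$ \textit{periodic} if its flow line covers a closed orbit of $M_1$. Every open subset of $\mO$ contains periodic points from infinitely many different closed orbits. An element $g$ with $\tau(g) \neq 0$ fixes at most one point of $\mO$, so distinct periodic flow lines have no endpoints in common. By (A), the group $H$ is convex cocompact with non-empty domain of discontinuity $\Omega(H)$.

\begin{Lem}
\label{escapelem}
The points of $\mO$ whose forward endpoints lie in $\Omega(H)$ form a dense open set, and the same is true for backward endpoints.
\end{Lem}

\begin{proof}
The set is open by continuity. If it is not dense then there is a horizontal segment $I$ all of whose forward endpoints lie in the limit set of $H$. The forward rays from $I \times \{0\}$ stay a bounded distance from the convex hull of this limit set. So the segments $I \times \{n\}$, whose lengths tend to infinity, project into a compact part of the preimage of $F$ in $M_H$.

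No component of this preimage is compact, since a finite index subgroup of $\pi_1(F)$ has the whole sphere as its limit set. Hence a compact, connected, essential subsurface with non-empty boundary contains arbitrarily long horizontal segments. By Scott's theorem this subsurface embeds in a finite cover of $F$. This contradicts the minimality of the horizontal foliation in that cover. For backward endpoints, use vertical segments.
\end{proof}

\section{Choosing the cover}
\label{coversect}

If $X$ embeds in a cover of $M_1$ below $M_H$, we define the \textit{weight} of a connection in that cover to be the intersection number of its path with this one copy of $X$. Lengths and weights add when connections are concatenated. Let $Z \subset M_H$ be the closed neighborhood of $X$ of radius $(m+6)\Delta$, and let $\tZ \subset \tM$ be its preimage.

\begin{Lem}
\label{coverlem}
There is an integer $K$ such that, for infinitely many $k$, there is a cover $M_H \to M_2 \to M_1$, with $M_2 \to M_1$ of degree $k$, that has the following properties:
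\begin{enumerate}
\item $Z$ embeds in $M_2$.
\item Some box of $M_2$ has two connections to itself with weight zero and consecutive lengths.
\item For any boxes $b$, $b'$ of $M_2$ there is an integer $w$ with $|w| \leq 4$ such that there are connections from $b$ to $b'$ of weight $w$ and of every length $n \geq Kk$.
\end{enumerate}
\end{Lem}

\begin{proof}
We first enlarge $H$ so as to connect the boxes near $X$. Let $b_0$ be a box of $M_H$ with its corner on a hub, in one of the unused quadrants. By Lemma~\ref{fanlem}, no flow line through the interior of a lift of $b_0$ meets $\tX$. Make a finite list of pairs of boxes, consisting of $(b, b_0)$ and $(b_0, b)$ for each box $b \subset Z$, and two more copies of $(b_0, b_0)$. Choose lifts $b_i, b_i' \subset \tM$ of the boxes in the $i$th pair.

By Lemma~\ref{escapelem}, there are interior points $z_i \in b_i$ and $z_i' \in b_i'$ such that the forward endpoint $\xi_i^+$ of $z_i$ and the backward endpoint $\xi_i^-$ of $z_i'$ lie in $\Omega(H)$. We can choose all these points over different closed orbits of $M_1$, so that the $\xi_i^\pm$ lie in different $H$-orbits. The group $H$ acts freely and properly on $\mathbb{H}^3 \cup \Omega(H)$, and $\tZ$ accumulates only on the limit set. So we can choose closed half spaces $U_i^\pm$ around the points $\xi_i^\pm$ small enough that:
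\begin{itemize}
\item The half spaces $hU_i^\pm$, for $h \in H$, are disjoint from each other and from $\tZ$.
\item The $2\Delta$-neighborhood of the forward ray from $z_i$ meets none of them except $U_i^+$, and that of the backward ray from $z_i'$ meets none of them except $U_i^-$.
\end{itemize}

Apply Lemma~\ref{mixinglem} with $T = T'$ large, to get connections from $b_i$ to $g_i b_i'$ with paths $\alpha_i$. For the last two pairs on the list, use the two different lengths allowed by the Lemma. The track of $\alpha_i$ is a uniform quasi-geodesic that follows the ray to $\xi_i^+$ for time $T$. As $T \to \infty$, the rest of the track and the box $g_i b_i'$ therefore converge to $\xi_i^+$. The symmetric statement holds for $g_i^{-1}\alpha_i$ and $\xi_i^-$. So for large $T$, the path $\alpha_i$ meets none of the half spaces except $U_i^+$, which contains $g_i b_i'$, and $g_i^{-1}\alpha_i$ meets none except $U_i^-$, which contains $g_i^{-1}b_i$. Moreover, for any fixed $o \in \mathbb{H}^3$ we have $g_i o \to \xi_i^+$ and $g_i^{-1} o \to \xi_i^-$. Thus for large $T$, the element $g_i$ takes the complement of $U_i^-$ into $U_i^+$.

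We are now in the setting of Klein's combination theorem. A reduced word in $H$ and the $g_i$ that begins with $hg_i^{\pm 1}$ takes $\tZ$ into $hU_i^\pm$. So the group $H'$ generated by $H$ and the $g_i$ is the free product of $H$ with a free group, and $Z$ embeds in $M_{H'}$. Being a non-trivial free product, $H'$ has infinite index in $\Gamma$.

Suppose $\alpha_i$ meets $g\tX$, where $g \in H' \setminus H$. Then the reduced word for $g$ must have the form $g_i g'$. The path $g_i^{-1}\alpha_i$ meets $g'\tX$ and $g'$ does not begin with $g_i^{-1}$, so $g' \in H$. Hence the only translates of $\tX$ under $H'$ that $\alpha_i$ can meet are $\tX$ and $g_i\tX$. The track meets $\tX$ at most once, so $|\alpha_i \cdot \tX| \leq 2$ by~\eqref{boxeq}, and this number is zero if $b_i$ is a lift of $b_0$. The same holds for $g_i\tX$ and $b_i'$. Thus in $M_{H'}$, every box in $Z$ has connections to and from $b_0$ with weights at most two in absolute value, and $b_0$ has two connections to itself with weight zero and consecutive lengths.

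By (B), there are finite covers $M_2$ of arbitrarily large degree $k$ in which the union of $Z$ and the paths of these connections embeds. The weights are unchanged, so (1) and (2) hold. In the rest of the proof, the implied constants do not depend on $M_2$.

Let $b$ be a box of $M_2$ that is not contained in $Z$. The Markov partition lifts to one with $O(k)$ rectangles for the return map of the flow on $M_2$, and its transition matrix is irreducible. After a bounded time, the image of $b$ crosses one of the rectangles horizontally. It follows that some interior point $z \in b$ flows, in time $O(k)$, into a rectangle that meets $X$. Let $n$ be the least positive integer such that $\psi_n(z)$ is within $4\Delta$ of $X$. Then $m < n = O(k)$, and the flow segment from $z$ to $\psi_n(z)$ stays more than $3\Delta$ from $X$. Lemma~\ref{mixinglem}, with $T = n - m$ and $T' = 0$, gives a connection of length $n$ from $b$ to a box in $Z$ whose path misses $X$. Reversing time, we also find a connection of weight zero and length $O(k)$ from a box in $Z$ to $b$.

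Thus any two boxes are joined by a connection that passes through $b_0$, has length $O(k)$ and has weight at most four in absolute value. By inserting copies of the two connections in (2), we can increase its length by any sufficiently large amount without changing its weight. This proves (3).
\end{proof}

\section{Distance}
\label{distsect}

Fix a cover $M_2$ as in Lemma~\ref{coverlem} and let $s = Kk$. Let $L \subset M_2$ be the union of the two hubs of $X$, which are closed orbits, and let $N = M_2 \setminus L$. Intersection with the blades defines a class $\rho \in H^1(N;\ZZ)$. Define
\[
u = \tau + s\rho.
\]
This class takes the values $\pm rs$ on the meridians of $L$, and it is primitive by Lemma~\ref{coverlem}(2).

The manifold $N$ is the mapping torus of a pseudo-Anosov map of a punctured surface. We use Fried's description of its fibered cone~\cite{fried:fib, fried:cross}: the closure of the cone consists of the classes that are non-negative on all closed orbits, including those in the boundary tori obtained by blowing up $L$. Each primitive integral class in the open cone is dual to a connected cross section of the flow. The return map to this section is pseudo-Anosov, and its foliations are the traces of the two invariant foliations of the flow.

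The class $\rho$ is non-negative on the closed orbits in $N$. It vanishes on those in the boundary tori, which can be pushed into unused quadrants. Since $\tau$ is in the open cone, so is $u$. Let $P$ be the corresponding fiber and $\phi$ its monodromy. We will regard $P$ as a punctured surface, with the singular flat metric determined by $\phi$.

\begin{Lem}
\label{distlem}
The displacement of $\phi^{rs}$ on $\mC(P)$ is at least $r/8$.
\end{Lem}

The proof assigns to each arc or loop the time at which it turns from vertical to horizontal. This is modeled on the balance time of Masur and Minsky~\cite{mm}.

\begin{proof}
Let $N_\infty$ be the infinite cyclic cover of $N$ defined by $u$. Its space of flow lines is $P$, on which a generator of the deck group acts as $\phi$. The boxes of $M_2$, less their corners when these lie on $L$, lift to $N_\infty$. Each lifted box projects to an immersed rectangle in $P$ with horizontal and vertical sides. This rectangle has a singular point or puncture at one corner and contains no others.

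Fix one lifted box. Define the \textit{height} $h(b)$ of a lifted box $b$ by taking any path from the base point of the fixed box to that of $b$, and adding the change in $t$ along it to $s$ times the intersection number of its projection with $X$. This integer does not depend on the path, because $u$ vanishes on loops in $N_\infty$. Each box of $M_2$ has exactly one lift at each height, and a lifted connection of length $n$ and weight $w$ increases height by $n + sw$. So Lemma~\ref{coverlem}(3) implies:
\begin{equation}
\label{heighteq}
\text{if } h(b') - h(b) \geq 5s \text{ then a lifted connection runs from $b$ to $b'$.}
\end{equation}

Every vertex $x$ of $\mC(P)$ has a flat geodesic representative made of saddle connections, none of which is horizontal or vertical. (If $x$ is the core of a flat cylinder, use a boundary component of the maximal cylinder.) If $x$ and $y$ are adjacent then their saddle connections do not cross transversely at interior points, since such a crossing would link the endpoints of two lifts to the universal cover. See~\cite[Section 2]{mt}. For each $x$, choose a saddle connection $\sigma_x$ in such a representative, and one of its ends. The group generated by $\phi$ acts freely on the vertices, so we can make these choices equivariantly.

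The chosen end of $\sigma_x$ leaves a singular point or puncture in some quadrant. The lifted boxes in this quadrant form a sequence $(b_n)_{n \in \ZZ}$ along the corresponding singular orbit. The segment $\sigma_x$ starts at the corner of each of their rectangles and cannot end in it, so an initial part of $\sigma_x$ crosses the rectangle from side to side or from bottom to top. The rectangles become tall and thin as $n \to \infty$ and short and wide as $n \to -\infty$. Hence there is an $n$ such that $\sigma_x$ crosses $b_n$ from bottom to top and crosses $b_{n+1}$ from side to side. Take the least such $n$, write $b_x^- = b_n$ and $b_x^+ = b_{n+1}$, and set $h(x) = h(b_x^-)$. By equivariance,
\begin{equation}
\label{shifteq}
|h(\phi^j(x)) - h(x)| = |j|.
\end{equation}

The base points of $b_x^-$ and $b_x^+$ are joined by a path made of a unit flow segment and an arc in the interior of each box. If its projection to $M_2$ meets $X$ then it lies in $Z$, so its intersection number with $X$ can be computed in $M_H$. By~\eqref{boxeq} and Lemma~\ref{fanlem}, this number is at most three. Thus $h(b_x^+) \leq h(x) + 3s + 1$.

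Suppose that $h(y) - h(x) > 8s$. Then $h(b_y^-) - h(b_x^+) \geq 5s$, so by~\eqref{heighteq} there is a connection from $b_x^+$ to $b_y^-$. Consider the rectangle in which these two boxes cross. It runs the full height of $b_x^+$, so $\sigma_x$ crosses it from side to side. It runs the full width of $b_y^-$, so $\sigma_y$ crosses it from bottom to top. The two segments therefore meet in this rectangle, which contains no singular point or puncture. They are transverse: in absolute value, the slope of $\sigma_x$ is at most the ratio of height to width for $b_x^+$, while the slope of $\sigma_y$ is at least the strictly larger ratio for $b_y^-$. So $x$ and $y$ are not adjacent.

Thus $h$ changes by at most $8s$ along each edge of $\mC(P)$. By~\eqref{shifteq}, we have $d(x, \phi^{rs}(x)) \geq rs/8s = r/8$ for every vertex $x$.
\end{proof}

\section{The main theorems}
\label{proofsect}

\begin{proof}[Proof of Theorem~\ref{bookthm}]
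By Lemma~\ref{pronglem}, $M$ has a fibered cover $M_1$, of some degree $n_1$, whose monodromy has a singularity with $r \geq \max\{3, 8d\}$ prongs. Fix $X$ as in Lemma~\ref{fanlem} and $K$ as in Lemma~\ref{coverlem}. For each of the covers $M_2$ given by that Lemma, define $s$, $L$, $N$, $u$, $P$ and $\phi$ as in Section~\ref{distsect}.

Modulo $rs$, the class $u$ vanishes on the meridians of $L$. It therefore defines a surjection $\pi_1(M_2) \to \ZZ/rs$, and a connected, unbranched cover $M_3 \to M_2$ of degree $rs$. The preimage of $N$ in $M_3$ fibers over the circle with class $u/rs$, fiber $P$ and monodromy $\phi^{rs}$. Each meridian of $L$ lifts to a loop on which this class is $\pm 1$. So the fiber meets the boundary of a tubular neighborhood of each component of the preimage of $L$ in a single longitude. Thus the preimage of $L$ is the binding of an open book for $M_3$ with page $P$. By Lemma~\ref{distlem}, its displacement is at least $r/8 \geq d$.

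A fiber minimizes the Thurston norm in its class~\cite{thurston}. In $N$, the class $\tau$ is dual to a cover of $F$ of degree $k$ with $\tau(L)$ punctures, and $\rho$ is dual to the blades of $X$. By the triangle inequality,
\[
-\chi(P) \leq k|\chi(F)| + \tau(L) + Kk|\chi(X)|.
\]
The degree of $M_3$ over $M$ is $n = n_1 k \cdot rs = n_1 r K k^2$. None of the numbers $n_1$, $r$, $K$, $\chi(F)$, $\chi(X)$ and $\tau(L)$ depends on $k$. Hence $-\chi(P) \leq C\sqrt{n}$ for a constant $C$, and there are infinitely many choices of $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Apply Theorem~\ref{bookthm} with $d = 5$. By Lemma~\ref{stronglem}, each of the open books induces a strongly irreducible splitting. Its genus is $1 - \chi(P) \leq (C+1)\sqrt{n}$. The ratio $\chi^{sh}_-/n$ therefore tends to zero along these covers.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{towercoro}]
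Suppose the first $i-1$ covers in the tower have been chosen. By residual finiteness, the last of them has a finite cover with injectivity radius at least $i$. Theorem~\ref{mainthm} gives a finite cover of that manifold with a strongly irreducible splitting whose genus is less than $1/i$ times its degree. Take this to be the $i$th cover.
\end{proof}

\end{document}
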